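\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{theoremalph}{Theorem}
\renewcommand{\thetheoremalph}{\Alph{theoremalph}}
\theoremstyle{definition}
\newtheorem{mydef}[equation]{Definition}
\newtheorem{construction}[equation]{Construction}
\newtheorem{notation}[equation]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Fpbar}{\overline{\F}_p}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fn}{\mathfrak{n}}
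\newcommand{\fp}{\mathfrak{p}}
\newcommand{\uH}{\mathrm{H}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\KU}{\mathrm{KU}}
\newcommand{\MU}{\mathrm{MU}}
\newcommand{\Mfg}{\mathsf{M}_{\mathrm{FG}}}
\newcommand{\Otop}{\cO^{\mathrm{top}}}
\newcommand{\Osyn}{\cO^{\mathrm{syn}}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}
\title{Even-periodic refinements of algebraic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that every smooth proper curve over $\Z[1/N]$ carries a sheaf of even-periodic Landweber exact $\E_\infty$-rings of height two, and that any line bundle of large degree occurs as its $\pi_2$.
For a curve of genus $g\geq 1$ over the Witt vectors of $\Fpbar$ with $p>4g$, we find the exact threshold: all line bundles of degree $d$ occur if and only if $d\geq g$.
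As an example, we construct an $\E_\infty$-ring with homotopy ring $\Z[x,y]$ which has height two at every prime.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section*{Introduction}

The modular curve $X_1(5)$ is a projective line over $\Z[1/5]$. The theory of topological modular forms equips it with a sheaf of $\E_\infty$-rings \cite{HL16}, and the connective cover of the global sections has homotopy ring $\Z[1/5][x,y]$, with $x$ and $y$ in degree $2$. One may wonder how much of this is due to elliptic curves. Does the projective line carry such a sheaf over $\Z$ itself? Does an arbitrary curve?

These questions belong to the \emph{realisation problem} of Goerss \cite{Goe09}, which asks for lifts of flat maps $X\to\Mfg$ to sheaves of $\E_\infty$-rings. Such a lift is called an \emph{even-periodic refinement}. There is by now a good general theory of these objects: Mathew--Meier \cite{MM15} study their module categories, and Carrick--Davies--van Nigtevecht \cite{CDvN} place their descent spectral sequences in synthetic spectra. Examples are much harder to come by. Those of height at least two are usually obtained from Lurie's theorem on $p$-divisible groups; see \cite{BL10,HL10,Law10}. On a proper curve of genus $g$, that theorem requires a versal family of $p$-divisible groups of height two, and the Kodaira--Spencer isomorphism then forces $\pi_2$ to have degree $g-1$. To our knowledge, the proper curves refined so far in height two are all of modular origin.

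In this article, we show that no such origin is needed. Call a line bundle $\omega$ on $X$ \emph{realisable} if there is a flat map $X\to\Mfg$ with an even-periodic refinement $\Otop_X$ such that $\pi_2\Otop_X\cong\omega$.

\begin{theoremalph}[Th.\,\ref{thm:integral}]\label{thmA}
Let $\Lambda$ be $\Z[1/N]$ for some $N\geq1$, or more generally the ring of integers of a number field with a multiple of its discriminant inverted. Let $X$ be a smooth proper curve of genus $g$ over $\Lambda$. Then every line bundle on $X$ of degree greater than $14g$ is realisable, by a refinement which has height two at every maximal ideal of $\Lambda$.
\end{theoremalph}

No further primes are inverted, not even $2$ or $3$. In particular, the graded ring $\bigoplus_{j\geq0}\uH^0(X,\omega^{j})$ is the homotopy ring of an $\E_\infty$-ring (Cor.\,\ref{cor:rings}). For the projective line over $\Z$, this ring is $\Z[x,y]$.

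At a single prime, we can locate the boundary between existence and nonexistence.

\begin{theoremalph}[Th.\,\ref{thm:threshold}]\label{thmB}
Let $X$ be a smooth proper curve of genus $g\geq1$ over $W(\Fpbar)$, and let $\omega$ be a line bundle of degree $d$.
\begin{enumerate}[label=\upshape(\arabic*)]
\item If $\omega$ is realisable, then $d\geq g-1$. If moreover $d=g-1$, then $\omega^{2(p-1)}\cong\Omega^{p-1}$ on the special fibre.
\item If $(p-1)(d-g+1)\geq 4g-1$, then $\omega$ is realisable.
\end{enumerate}
In particular, if $p>4g$, then all line bundles of degree $d$ on $X$ are realisable if and only if $d\geq g$.
\end{theoremalph}

Thus Lurie's theorem operates in the lowest degree that is possible at all. For $p>4g$, one degree higher, every curve and every line bundle occur.

Behind both results is a description of the height invariants $v_1$ and $v_2$ that can appear. The local lifts of Frobenius modulo $p^2$ define a rank two bundle $\cE$ on the special fibre, which is an extension of $\cO$ by $\Omega^{-p}$. We say that a section of $\cE\otimes\omega^{p-1}$ is \emph{nondegenerate} if it vanishes nowhere and its image in $\omega^{p-1}$ has only simple zeros.

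\begin{theoremalph}[Pr.\,\ref{prop:hasse} and Th.\,\ref{thm:criterion}]\label{thmC}
Let $X$ be a smooth proper curve over $W(\Fpbar)$ and $\omega$ a line bundle of positive degree. Every even-periodic refinement with $\pi_2\cong\omega$ determines a nondegenerate section of $\cE\otimes\omega^{p-1}$, from which $v_1$ and $v_2$ can be read off. If $\uH^1(\cE\otimes\omega^{p-1})=0$, then every nondegenerate section arises in this way.
\end{theoremalph}

The closest earlier work is that of Lawson--Naumann \cite{LN12}. They reduce the existence of an $\E_\infty$-structure on a form of $\mathrm{BP}\langle2\rangle$ to the invariance of a certain subring under the Frobenius lift of a $K(1)$-localised Lubin--Tate ring. They verify this at $p=2$ using elliptic curves, and they point out that the question makes sense without them. The topological part of our argument follows their paper and Behrens' construction of $\mathrm{tmf}$ \cite{Beh14}.

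What is new is a method for solving this kind of invariance problem on a given curve. We treat the identification of each supersingular disc with Lubin--Tate space as an unknown. If a local parameter $x$ is given weight $1$ and $p$ is given weight $2$, then the Lubin--Tate Frobenius is, to leading order, a reflection $x\mapsto\kappa p/x$. Changing the identification corrects the regular part of an error term, and changing the Frobenius lift on the ordinary locus corrects its polar part. In each weight a finite-dimensional problem remains, and it is governed by $\uH^1(\cE\otimes\omega^{p-1})$.

Let us also say what we do not prove. The map $X\to\Mfg$ is an output of the construction: we can prescribe $v_1$ and $v_2$, but not the whole formal group. We do not decide which pairs $(X,\omega)$ are realisable in the degrees left open by Th.\,\ref{thmB}, and we do not claim that the constant in Th.\,\ref{thmA} is optimal.

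\subsection*{Outline}

In \S\ref{sec:power}, we recall the power operation in height one and compute the leading term of its restriction to a height two theory. In \S\ref{sec:hasse}, we study the bundle $\cE$ and attach a section to every refinement. The main construction is in \S\ref{sec:realise}: we match the local and global Frobenius lifts by successive approximation (Th.\,\ref{thm:approx}) and then assemble a sheaf of $\E_\infty$-rings (Pr.\,\ref{prop:glue}). In \S\ref{sec:applications}, we deduce the three theorems above and describe the descent spectral sequences of the new examples.

\subsection*{Conventions}
\begin{itemize}
\item Curves are smooth and proper, with geometrically connected fibres.
\item The letter $k$ denotes an algebraic extension of $\F_p$, and $\sigma$ is the Frobenius of $W(k)$. For a curve $X$ over $W(k)$, we write $X_k$ for the special fibre and $\Omega$ for the canonical bundle of $X_k$. Cohomology groups written without a space are those of $X_k$.
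\item \emph{Even-periodic} means even and weakly periodic. An even-periodic refinement is a sheaf of even-periodic $\E_\infty$-rings on the small \'etale site, with $\pi_0=\cO_X$, whose formal groups define a flat map $X\to\Mfg$.
\item The invariants $v_1$ and $v_2$ are the leading coefficients of the $p$-series modulo $p$ and modulo $(p,v_1)$. They are sections of $\omega^{p-1}$ and $\omega^{p^2-1}$.
\end{itemize}

\section{Power operations in heights one and two}\label{sec:power}

Let $B$ be a $p$-local even-periodic $\E_\infty$-ring with $\pi_0B$ torsion-free. For a space $Z$, the total power operation modulo transfers
\[
P\colon B^0(Z)\to B^0(Z\times B\Sigma_p)/\mathrm{tr}
\]
is a ring homomorphism, natural in $Z$ and $B$. Its restriction to the trivial subgroup is the $p$-th power map to $B^0(Z)/p$. We refer to \cite{And95} and \cite[\S2]{LN12} for these facts. In this section, we extract from $P$ the algebraic data to be glued later.

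\subsection{Frobenius structures}

\begin{mydef}
Let $A$ be a $p$-complete torsion-free ring and $\omega$ an invertible $A$-module. A \emph{Frobenius structure} on $(A,\omega)$ consists of a ring endomorphism $\psi$ of $A$ lifting Frobenius and a $\psi$-semilinear map $\varphi\colon\omega\to\omega$ whose linearisation is an isomorphism.
\end{mydef}

Call an $\E_\infty$-ring $B$ \emph{ordinary} if it is $K(1)$-local and even-periodic, with $\pi_0B$ torsion-free. Then $B^0(B\Sigma_p)/\mathrm{tr}=\pi_0B$, so $P$ acts on $\pi_0B$ and on $\pi_2B=\widetilde B^0(S^2)$. Write $\KU^\vee_*B=\pi_*L_{K(1)}(\KU\otimes B)$.

\begin{lemma}\label{lem:ordinary}
If $B$ is ordinary, then $\psi=P$ and $\varphi=P/p$ form a Frobenius structure on $(A,\omega)=(\pi_0B,\pi_2B)$, and $\varphi(w)\equiv w^p/v_1$ modulo $p$. Moreover, $\KU^\vee_0B$ is the ring of functions on the pro-\'etale $\Z_p^\times$-torsor of $\varphi$-fixed generators of $\omega$.
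\end{lemma}

\begin{proof}
By Landweber exactness, $\widetilde A=\KU_0^\vee B$ is the ring of functions on the $\Z_p^\times$-torsor of isomorphisms between $\widehat{\mathbf G}_m$ and the formal group of $B$. In particular, $\widetilde A/p$ is faithfully flat over $A/p$. The Bott class $b$ generates $\widetilde A\otimes_A\omega$, and it satisfies $P(b)=pb$ and $v_1=b^{p-1}$. Writing $w=ab$, we get $P(w)=p\,\psi(a)b$, which gives the first two claims. The $\varphi$-fixed generators also form a $\Z_p^\times$-torsor \cite[Pr.\,4.1.1]{Kat73}, and $b$ defines an equivariant map between the two torsors.
\end{proof}

We use the following case of $K(1)$-local obstruction theory.

\begin{theorem}[Goerss--Hopkins]\label{thm:GH}
Let $\widetilde A_*$ be an even-periodic, $p$-complete, torsion-free $\theta$-algebra over $\KU^\vee_*$ with Adams operations. Suppose that $\widetilde A_0/p$ is an ind-\'etale $\Z_p^\times$-Galois extension of a smooth $k$-algebra. Then $\widetilde A_*\cong\KU_*^\vee B$ for some $K(1)$-local $\E_\infty$-ring $B$. If $B'$ is ordinary, then every map $\KU_*^\vee B\to\KU_*^\vee B'$ of $\theta$-algebras with Adams operations is induced by an $\E_\infty$-map.
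\end{theorem}

The obstructions to both statements lie in $\theta$-algebra cohomology in degrees at least $2$. These groups vanish because $\widetilde A_0/p$ is formally smooth and the coefficients have no higher $\Z_p^\times$-cohomology. See \cite{GH04}, \cite[Th.\,7.1, Lm.\,7.5]{Beh14}, and \cite[\S5]{LN12}, the last of which includes the prime $2$.

\begin{cor}\label{cor:K1}
Let $A$ be $p$-complete and torsion-free, with $A/p$ smooth over $k$. Every Frobenius structure on a pair $(A,\omega)$ is that of an ordinary $\E_\infty$-ring $B$. If $B'$ is ordinary, then every map of Frobenius structures $(A,\omega)\to(\pi_0B',\pi_2B')$ which identifies $\pi_2B'$ with the base change of $\omega$ is induced by an $\E_\infty$-map $B\to B'$.
\end{cor}

\begin{proof}
Let $\widetilde A$ be the $p$-complete ring of functions on the torsor of $\varphi$-fixed generators. The map $\psi$ extends uniquely to a Frobenius lift of $\widetilde A$, which commutes with $\Z_p^\times$. Sending the Bott class to the tautological generator makes $\bigoplus_j\widetilde A\otimes_A\omega^j$ a $\theta$-algebra to which Th.\,\ref{thm:GH} applies. The $K(1)$-local Adams spectral sequence of the resulting ring $B$ is concentrated on the zero line, so $\pi_*B=\bigoplus_j\omega^j$, with the given Frobenius structure. By Lm.\,\ref{lem:ordinary}, a map of Frobenius structures induces a map $\KU_*^\vee B\to\KU_*^\vee B'$, and we apply Th.\,\ref{thm:GH} again.
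\end{proof}

\subsection{The Frobenius structure of a height two theory}

\begin{notation}\label{not:fil}
Let $R=W(k)[[x]]$, and let $\cK$ be the $p$-completion of $R[1/x]$. Its elements are the series $\sum_{j\in\Z}a_jx^j$ with $a_j\in W(k)$ and $a_j\to0$ as $j\to-\infty$. Set
\[
\Fil^m=\Bigl\{\textstyle\sum a_jx^j\in\cK \Bigm| 2\operatorname{ord}_p(a_j)+j\geq m\text{ for all }j\Bigr\}.
\]
This filtration is multiplicative and complete, each $\Fil^m$ is $p$-adically closed, and $1+\Fil^m$ is a group for $m\geq1$. An element of $\Fil^m/\Fil^{m+1}$ is a series $\sum_j e_j\,p^{(m-j)/2}x^j$ with $e_j\in k$, where $j\leq m$ and $j\equiv m$ modulo $2$. In congruences, elements of $k$ stand for arbitrary lifts to $W(k)$.

A Frobenius lift of $\cK$ is determined by $y=\psi(x)$: it sends $\sum a_jx^j$ to $\sum\sigma(a_j)y^j$. A Frobenius structure on $(\cK,\cK w)$ is therefore recorded by the pair
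\[
(y,\lambda)=(\psi(x),\ \varphi(w)/w).
\]
\end{notation}

For elliptic curves, the pole in the next statement goes back to Deligne and Dwork \cite{Dwo69}; see also Katz's theory of the canonical subgroup \cite[\S3]{Kat73}.

\begin{prop}\label{prop:local}
Let $E$ be a $K(2)$-local even-periodic $\E_\infty$-ring with $\pi_0E=R$ and $\pi_2E=Rw$, whose formal group has height two at the closed point. Write $v_1=uw^{p-1}$ and $v_2=cw^{p^2-1}$. Then $u\equiv ax$ modulo $(p,x^2)$ for some $a\in k^\times$. The Frobenius structure on $\pi_0L_{K(1)}E=\cK$ satisfies
\begin{equation}\label{eq:leading}
y\equiv\kappa\,\frac px \pmod{\Fil^2},\qquad \lambda\in\frac1{ax}\,(1+\Fil^1),\qquad\text{where }\kappa=\frac{c}{a^{p+1}}\in k^\times.
\end{equation}
\end{prop}

\begin{proof}
Choose a $p$-typical coordinate $T\in\widetilde E^0(\mathbf{CP}^\infty)$ restricting to $w$. The $(p-1)$-st roots of unity then act linearly, and $[p](T)=T\,G(T^{p-1})$ for a power series $G$. We may take $u$ and $c$ to be the coefficients of $T^p$ and $T^{p^2}$ in $[p](T)$. All coefficients below $T^{p^2}$ lie in $(p,u)$, and $c$ is a unit, so
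\[
G(z)=p\,\varepsilon_0(z)+uz\,\varepsilon_1(z)+cz^{p+1}\varepsilon_2(z)\qquad\text{with }\varepsilon_i\in1+zR[[z]].
\]
Let $t\in E^0(BC_p)$ be the restriction of $T$, and put $z=t^{p-1}$. Then
\[
Y=E^0(B\Sigma_p)/\mathrm{tr}=R[[z]]/G(z).
\]
This is a local ring with maximal ideal $\fn=(p,x,z)$, and the equation $G(z)=0$ shows that $p\in\fn^2$. We have $P(r)\equiv r^p$ modulo $z$, so $P$ carries $(p,x)$ into $\fn$.

The series $\iota(T)=P(T)\in Y[[T]]$ is a homomorphism from the formal group law $F$ of $E$ to $P^*F$, and $\iota(T)\equiv T^p$ modulo $\fn$. Its linear coefficient $\beta$ is given by $P(w)=\beta w$. The total power of $w$ is a Thom class for the permutation representation, restricting to $w^p$ on a fibre. Hence, up to a factor in $1+\fn$, the element $\beta$ is the Euler class $\prod_{i=1}^{p-1}[i](t)$. Since $[i](t)$ is $t$ times the Teichm\"uller lift of $i$, we find
\[
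\beta\in-z(1+\fn).
\]
For $p=2$, this uses that $-1\in1+\fn$.

We compare the coefficients of $T^{p^2}$ in $\iota([p]_F(T))=[p]_{P^*F}(\iota(T))$, modulo $\fn^2$. On the left, the coefficient of $T^{p^2}$ in $[p](T)^j$ lies in $\fn^2$ for $j\geq2$, so we obtain $c\beta$. On the right, let $r_j$ be the coefficient of $T^j$ in $[p](T)$. For $j<p^2$ we have $P(r_j)\in\fn$, so that $P(r_j)\iota(T)^j\equiv P(r_j)T^{pj}$. For $j\geq p^2$, the series $\iota(T)^j$ is divisible by $T^{p^2+1}$ modulo $\fn^2$. Therefore
\begin{equation}\label{eq:Pu}
P(u)\equiv c\beta\pmod{\fn^2}.
\end{equation}
If $u$ were in $(p,x^2)$, then $P(u)$ would be in $\fn^2$, and so would $z$. This is impossible, as $Y/(p,x)=k[z]/z^{p+1}$. Thus $u\equiv ax$ with $a\neq0$, and \eqref{eq:Pu} becomes $a^pP(x)\equiv c\beta$. Note also that $u\in ax(1+\Fil^1)$.

The map $E\to L_{K(1)}E$ induces an $R$-algebra map $Y\to\cK$ which sends $z$ to the unique root of $G$ in $p\cK$. This root is the fixed point of the $p$-adic contraction
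\[
z\longmapsto-\frac pu\cdot\frac{\varepsilon_0(z)}{\varepsilon_1(z)+cu^{-1}z^p\varepsilon_2(z)}
\]
of $p\cK$. The contraction carries $p\cK\cap\Fil^1$ into $-(p/u)(1+\Fil^1)$, so the fixed point lies in the latter set. It follows that $\fn^j$ maps into $\Fil^j$ and that $\beta$ maps into $(p/u)(1+\Fil^1)$. By naturality of $P$, the elements $y$ and $p\lambda$ are the images of $P(x)$ and $\beta$. This gives \eqref{eq:leading}.
\end{proof}

\subsection{Changing coordinates}

\begin{mydef}
A \emph{Lubin--Tate structure} on $(R,Rw)$ is a Morava E-theory $E$ of a height two formal group over $k$, together with a $W(k)$-algebra isomorphism $\pi_0E\cong R$ and a compatible isomorphism $\pi_2E\cong Rw$.
\end{mydef}

A Lubin--Tate structure gives a Frobenius structure $(y,\lambda)$ on $(\cK,\cK w)$ satisfying \eqref{eq:leading}. We now vary the identifications. For $m\geq1$, take
\[
f\in x^{-1}R\cap\Fil^m\qquad\text{and}\qquad h\in R\cap\Fil^m.
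\]
Let $\gamma$ be the $W(k)$-algebra automorphism of $R$ with $\gamma(x)=x(1+f)$, and extend it to $Rw$ by $w\mapsto(1+h)w$. We call this a \emph{move of weight $m$}. These moves form a closed subgroup of the automorphism group of $(R,Rw)$, and the subgroups shrink to the identity as $m$ grows.

On the classes of such $f$ and $h$ in $\Fil^m/\Fil^{m+1}$, define an additive operation by
\[
(e\,p^ix^j)^*=e^p\kappa^j\,p^{i+j}x^{-j}.
\]

\begin{lemma}\label{lem:move}
Composing a Lubin--Tate structure with a move of weight $m$ replaces $(y,\lambda)$ by a pair $(y',\lambda')$ with
\[
y'\equiv y-\frac{\kappa p}{x}(f+f^*)\pmod{\Fil^{m+2}},\qquad \frac{\lambda'}{\lambda}\equiv1-f+h-h^*\pmod{\Fil^{m+1}}.
\]
\end{lemma}

\begin{proof}
The automorphism $\gamma$ extends to $\cK$ and preserves the filtration. For $r\in\Fil^n$, we have $\gamma(r)\equiv r+fx\,dr/dx$ modulo $\Fil^{n+m+1}$. By \eqref{eq:leading}, the map $\psi$ carries $R\cap\Fil^n$ into $\Fil^n$, and on leading terms it is the substitution $x\mapsto\kappa p/x$, combined with Frobenius on coefficients.

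The new Frobenius lift is $\psi'=\gamma\psi\gamma^{-1}$. Modulo $\Fil^{m+2}$, we have
\[
\gamma^{-1}(x)\equiv x-xf,\qquad \psi(xf)\equiv\frac{\kappa p}{x}f^*,\qquad \gamma(y)\equiv y-\frac{\kappa p}{x}f.
\]
Together these give the first formula. The new multiplier is determined by $\psi'(1+h)\,\lambda'=\gamma(\lambda)(1+h)$. Modulo $\Fil^{m+1}$, we have $\gamma(\lambda)/\lambda\equiv1-f$ and $\psi'(h)\equiv h^*$, which gives the second.
\end{proof}

\section{The Hasse section of an even-periodic refinement}\label{sec:hasse}

In this section, $X$ is a curve of genus $g$ over $W(k)$ and $\omega$ is a line bundle on $X$. We package the first-order content of Pr.\,\ref{prop:local} as a section of a vector bundle.

\subsection{The Deligne--Illusie bundle}

\begin{construction}
The lifts of absolute Frobenius to open subschemes of $X\otimes\Z/p^2$ form a torsor under $\Omega^{-p}$ on $X_k$; see \cite{DI87}. This torsor is the preimage of $1$ in an extension
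\[
0\to\Omega^{-p}\to\cE\to\cO\to0.
\]
An \'etale coordinate $x$ trivialises $\Omega^{-p}$ and $\cE$, in such a way that the lift with $\psi(x)=x^p+p\theta$ is the section $(1,\theta)$.
\end{construction}

Differentiating a Frobenius lift and dividing by $p$, as we do next, is a classical device. For lifts with poles it appears in the work of Ihara \cite{Iha82} and Mochizuki \cite{Moc96}.

\begin{lemma}\label{lem:wronskian}
Let $L$ be a line bundle on $X_k$. If $\cE\otimes L$ has a section whose image $v\in\uH^0(L)$ is nonzero, then $\uH^0(\Omega^{1-p}\otimes L^2)\neq0$.
\end{lemma}

\begin{proof}
Dividing the section by $v$ gives a Frobenius lift $\psi$ on a dense open set. Then $d\psi/p$ is a rational section of $\Omega^{1-p}$, given in a local parameter by $x^{p-1}+d\theta/dx$. It is nonzero, because the expansion of $d\theta/dx$ has no term in $x^{p-1}$. Since $v\theta$ is regular, so is $v^2\,d\psi/p$.
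\end{proof}

\begin{cor}\label{cor:vanishing}
If $g\geq1$ and $\deg L>(p+3)(g-1)$, then $\uH^1(\cE\otimes L)=0$.
\end{cor}

\begin{proof}
If $\uH^0(\cE\otimes L')\neq0$ for a line bundle $L'$, then $\deg L'\geq(p-1)(g-1)$. Indeed, either Lm.\,\ref{lem:wronskian} applies, or $\Omega^{-p}\otimes L'$ has a section and $\deg L'\geq2p(g-1)$. Since $\cE^\vee\cong\cE\otimes\Omega^p$, the group $\uH^1(\cE\otimes L)$ is dual to $\uH^0(\cE\otimes L')$ for $L'=\Omega^{p+1}\otimes L^{-1}$. This line bundle has degree less than $(p-1)(g-1)$.
\end{proof}

\subsection{The Hasse section}

\begin{mydef}
A section $\fh$ of $\cE\otimes\omega^{p-1}$ is \emph{nondegenerate} if it vanishes nowhere and its image $v_1\in\uH^0(\omega^{p-1})$ has only simple zeros. We write $S$ for the zero locus of $v_1$, and $U$ for the complement of $S$ in the $p$-adic completion of $X$.
\end{mydef}

Equivalently, $\fh/v_1$ is a Frobenius lift on $U$ modulo $p^2$ such that $\theta$ has a pole of order exactly one at each $s\in S$. Choose a local parameter $x$ and a generator $w$ of $\omega$ at $s$, and write
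\begin{equation}\label{eq:v2}
v_1=(ax+\cdots)w^{p-1},\qquad\theta=\kappa x^{-1}+\cdots,\qquad v_2=\kappa a^{p+1}w^{p^2-1}.
\end{equation}
The last formula defines a generator $v_2$ of $\omega^{p^2-1}|_S$ which is independent of the choices.

\begin{prop}\label{prop:hasse}
Let $\Otop_X$ be an even-periodic refinement with $\pi_2\cong\omega$, and let $\psi$ be the power operation on its $K(1)$-localisation. Then $\fh=v_1\psi$ is a nondegenerate section of $\cE\otimes\omega^{p-1}$, and \eqref{eq:v2} recovers the invariant $v_2$ of the formal group.
\end{prop}

We call $\fh$ the \emph{Hasse section} of the refinement.

\begin{proof}
By flatness, $v_1$ is nonzero, and $v_2$ is a nonzerodivisor on its finite zero scheme $S$, hence a unit there. On affine opens, $K(1)$-localisation inverts $v_1$ and completes at $p$. So Lm.\,\ref{lem:ordinary} gives a Frobenius lift $\psi$ on $U$.

Let $V$ be an affine open meeting $S$ in a single point $s$. Then $E=L_{K(2)}\Otop_X(V)$ has $\pi_0E=W(k(s))[[x]]$, and Pr.\,\ref{prop:local} shows that $v_1$ has a simple zero at $s$. By naturality of $P$, the expansion of $\psi(x)$ at $s$ is the element $y$ of that proposition. As $y\equiv x^p$ modulo $p$ and $y\equiv\kappa p/x$ modulo $\Fil^2$, the function $\theta=(y-x^p)/p$ has polar part $\kappa/x$ modulo $p$, where $\kappa=c/a^{p+1}$.
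\end{proof}

\section{Realising a Hasse section}\label{sec:realise}

We now work in the opposite direction. Until \S\ref{ssec:glue}, fix a curve $X$ over $W(k)$, a line bundle $\omega$, and a nondegenerate section $\fh$ with $S\neq\emptyset$. Then $U=\Spf A$ is affine. At each $s\in S$, choose a local parameter $x\in\cO_{X,s}$ and a generator $w$ of $\omega$. We put
\[
k_S=\prod_{s\in S}k(s),\qquad R=\prod_{s\in S}\widehat{\cO}_{X,s}=W(k_S)[[x]],\qquad\cK=R[1/x]^\wedge_p,
\]
and apply the results of \S\ref{sec:power} to each factor. The element $\kappa\in k_S^\times$ is given by \eqref{eq:v2}.

\subsection{Frobenius structures on the ordinary locus}

The element $x$ is a $p$-basis both of the function field of $X_k$ and of $k(s)((x))$. Hence a Frobenius structure on $(A,\omega)$ extends uniquely to $(\cK,\cK w)$, and we write $(y_U,\lambda_U)$ for the resulting pair.

\begin{mydef}
A \emph{gluing datum} is a Frobenius structure on $(A,\omega)$, together with a Lubin--Tate structure at each point of $S$, such that $(y_U,\lambda_U)=(y,\lambda)$. More generally, we say that two such structures \emph{agree to order $m$} if
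\[
y_U-y\in\Fil^{m+1}\qquad\text{and}\qquad\lambda_U/\lambda\in1+\Fil^m.
\]
\end{mydef}

For $n\geq1$, there are two ways to modify a Frobenius structure on $(A,\omega)$ without changing it modulo $p^n$.
\begin{enumerate}[label=(M\arabic*)]
\item Let $\xi$ be a section of $\Omega^{-p}$ over $U_k$, identified with its expansion in $\cK/p$. We can change $y_U$ by $p^n\xi$ modulo $p^{n+1}$. Indeed, the ring map $\psi+p^n\xi\colon A\to A/p^{n+1}$ lifts to an endomorphism of $A$ by formal smoothness, and $\varphi$ modulo $p^n$ lifts because $\omega$ is projective. This changes $\lambda_U$ by an uncontrolled factor in $1+p^n\cK$.
\item For $r\in A$, we can multiply $\varphi$, and so $\lambda_U$, by $1+p^nr$.
\end{enumerate}

\begin{lemma}\label{lem:absorb}
Assume that $\uH^1(\Omega^{-p}(2S))=\uH^1(\cO(S))=0$. Let $m\geq1$, and let $n\geq n'$ satisfy $2n\geq m+3$ and $2n'\geq m+1$. Suppose that
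\[
y_U-y\in\Fil^{m+1}+p^n\cK\qquad\text{and}\qquad\lambda_U/\lambda\in(1+\Fil^m)(1+p^{n'}\cK).
\]
Then we can modify the structure on $(A,\omega)$, keeping $\psi$ modulo $p^n$ and $\varphi$ modulo $p^{n'}$, so that it agrees with $(y,\lambda)$ to order $m$.
\end{lemma}

\begin{proof}
The first vanishing says that every element of $\cK/p$ is congruent modulo $x^{-2}R$ to a section of $\Omega^{-p}$ over $U_k$. As $p^nx^{-2}R\subseteq\Fil^{m+1}$, one application of (M1) therefore achieves $y_U-y\in\Fil^{m+1}+p^{n+1}\cK$. Repeating this and passing to the $p$-adic limit gives $y_U-y\in\Fil^{m+1}$. The hypothesis on $\lambda_U$ is preserved because $n\geq n'$.

The second vanishing says that $\cK/p=A/p+x^{-1}R/p$. As $p^{n'}x^{-1}R\subseteq\Fil^m$, the same argument with (M2) deals with $\lambda_U$.
\end{proof}

\subsection{Successive approximation}

Poles of low order cannot be removed freely, and we need to record which of them occur. Define $k$-subspaces of $k_S$ as follows:
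\begin{itemize}
\item $N_0$ consists of the coefficients of $x^{-1}$ of the sections of $\cO(S)$;
\item $N_1$ consists of the coefficients of $x^{-1}$ of the sections of $\Omega^{-p}(S)$;
\item $N_2$ consists of the coefficients of $x^{-2}$ of the sections of $\Omega^{-p}(2S)$.
\end{itemize}
Let $\ell\colon k_S\to k_S$ be the additive map $\ell(t)=t-\kappa^{1-p}t^{p^2}$.

\begin{mydef}\label{def:unobstructed}
The section $\fh$ is \emph{unobstructed} if the following hold.
\begin{enumerate}[label=(U\arabic*)]
\item $\uH^1(\Omega^{-p}(2S))=\uH^1(\cO(S))=0$.
\item The map $k_S\oplus k_S\to(k_S/\kappa^{-1}N_1)\oplus k_S$ sending $(f,h)$ to $(f+f^p,\ f-h+h^p)$ is surjective.
\item The map $k_S\to(k_S/\kappa^{-1}N_2)\oplus(k_S/N_0)$ sending $t$ to $(\ell(t),\ell(t))$ is surjective.
\end{enumerate}
\end{mydef}

\begin{theorem}\label{thm:approx}
If $\fh$ is unobstructed, then there is a gluing datum for which $\psi$ lifts $\fh/v_1$ and $\varphi(w)\equiv w^p/v_1$ modulo $p$.
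\end{theorem}

\begin{proof}
We construct structures agreeing to order $m$ by induction on $m$, and then take a limit.

\emph{The first step.} Choose a Frobenius structure on $(A,\omega)$ lifting $\fh/v_1$ and $w\mapsto w^p/v_1$. Choose $u,c\in R$ lifting $v_1/w^{p-1}$ and $v_2/w^{p^2-1}$, and let $F$ be the $p$-typical formal group law over $R$ with
\[
[p](T)=pT+_FuT^p+_FcT^{p^2}.
\]
Since $v_1$ has simple zeros, $F$ is a universal deformation at each point of $S$. The Goerss--Hopkins--Miller theorem \cite{GH04} thus gives Lubin--Tate structures. By Pr.\,\ref{prop:local} and \eqref{eq:v2}, we have $y_U-y\in\Fil^2+p^2\cK$. By Lm.\,\ref{lem:ordinary}, we have $\lambda_U/\lambda\in1+p\cK$. Now Lm.\,\ref{lem:absorb} with $(n,n')=(2,1)$ gives agreement to order $1$.

\emph{The error terms.} Suppose that we have agreement to order $m$. As $y_U-y$ is divisible by $p$, there are $e,e'\in\Fil^m/\Fil^{m+1}$ with
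\[
y_U-y\equiv-\frac{\kappa p}{x}\,e\pmod{\Fil^{m+2}},\qquad\frac{\lambda_U}{\lambda}\equiv1+e'\pmod{\Fil^{m+1}}.
\]
By Lm.\,\ref{lem:move}, a move of weight $m$ has the effect
\[
e\longmapsto e-f-f^*,\qquad e'\longmapsto e'+f-h+h^*.
\]
Write $e_j,e'_j,f_j,h_j\in k_S$ for the coefficients of $p^{(m-j)/2}x^j$. We are free to choose $f_j$ for $j\geq-1$ and $h_j$ for $j\geq0$. The terms $f^*$ and $h^*$ only involve exponents $j\leq1$. So for each $j\geq2$, we choose $f_j$ and then $h_j$ to make the new $e_j$ and $e'_j$ vanish. The remaining choices depend on the parity of $m$.

\emph{The case $m=2i$.} The new constant coefficients are $e_0-f_0-f_0^p$ and $e'_0+f_0-h_0+h_0^p$. By (U2), we can arrange that after the move $\kappa e_0\in N_1$ and $e'_0=0$. We then have
\[
y_U-y\in-\kappa e_0\,p^{i+1}x^{-1}+\Fil^{m+2}+p^{i+2}\cK,\qquad\lambda_U/\lambda\in(1+\Fil^{m+1})(1+p^{i+1}\cK).
\]
Apply (M1) with $n=i+1$ and a section of $\Omega^{-p}(S)$ with polar part $\kappa e_0x^{-1}$. Since $p^{i+1}R\subseteq\Fil^{m+2}$, this removes the first term of $y_U-y$. It preserves the statement about $\lambda_U$. Now Lm.\,\ref{lem:absorb} with $(n,n')=(i+2,i+1)$ gives agreement to order $m+1$.

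\emph{The case $m=2i+1$.} The new coefficients with $j=\pm1$ are
\begin{align*}
&e_1-f_1-\kappa^{-1}f_{-1}^p, && e'_1+f_1-h_1,\\
&e_{-1}-f_{-1}-\kappa f_1^p, && e'_{-1}+f_{-1}+\kappa h_1^p.
\end{align*}
For any $t\in k_S$, put $f_{-1}=t$, then $f_1=e_1-\kappa^{-1}t^p$ and $h_1=e'_1+f_1$. The first row vanishes, and the second becomes
\[
e_{-1}-\kappa e_1^p-\ell(t),\qquad e'_{-1}+\kappa(e_1+e'_1)^p+\ell(t).
\]
By (U3), we can arrange that after the move $\kappa e_{-1}\in N_2$ and $e'_{-1}\in N_0$. We then have
\begin{align*}
y_U-y&\in-\kappa e_{-1}\,p^{i+2}x^{-2}+\Fil^{m+2}+p^{i+3}\cK,\\
\lambda_U/\lambda&\in(1+e'_{-1}\,p^{i+1}x^{-1})(1+\Fil^{m+1})(1+p^{i+2}\cK).
\end{align*}
Apply (M1) with $n=i+2$ and a section of $\Omega^{-p}(2S)$ with leading term $\kappa e_{-1}x^{-2}$. Then apply (M2) with $n=i+1$ and a lift of a section of $\cO(S)$ with polar part $-e'_{-1}x^{-1}$. Since $p^{i+2}x^{-1}R\subseteq\Fil^{m+2}$ and $p^{i+1}R\subseteq\Fil^{m+1}$, this removes the two displayed leading terms. Now Lm.\,\ref{lem:absorb} with $(n,n')=(i+3,i+2)$ gives agreement to order $m+1$.

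\emph{The limit.} The passage from order $m$ to order $m+1$ does not change the structure on $(A,\omega)$ modulo $p^{\lceil m/2\rceil}$, and it never changes $\psi$ modulo $p^2$. So these structures converge $p$-adically to one with the required reductions. The composites of the moves converge to an automorphism of $(R,Rw)$. The limiting Lubin--Tate structure differs from the $m$-th one by a move of weight $m$. By Lm.\,\ref{lem:move}, in the limit both $y_U-y$ and $\lambda_U/\lambda-1$ lie in $\Fil^m+p^{\lceil m/2\rceil}\cK$ for every $m$. They are therefore zero.
\end{proof}

\subsection{Assembling the sheaf}\label{ssec:glue}

It remains to pass from gluing data to $\E_\infty$-rings. We use chromatic and arithmetic fracture squares, as in \cite{Beh14,LN12}.

\begin{prop}\label{prop:glue}
Let $\Lambda$ be either $W(k)$ or a ring as in Th.\,\ref{thmA}. Let $X$ be a curve over $\Lambda$ with a line bundle $\omega$. Suppose that for every maximal ideal $\fp$ of $\Lambda$, we are given a gluing datum on the base change of $X$ to $\Lambda^\wedge_\fp=W(\Lambda/\fp)$. Then $X$ has an even-periodic refinement with $\pi_2\cong\omega$ which induces the given Frobenius structures on the ordinary loci. Its formal group has height two exactly along the given sets $S$.
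\end{prop}

\begin{proof}
\emph{An affine cover.} The bundle $\omega$ has positive degree, so it is ample. For large $n$, the module $\uH^0(X,\omega^n)$ is projective of rank at least two and commutes with base change. It therefore contains a section $s_1$ which is nonzero on every fibre. The zero scheme of $s_1$ is finite over $\Lambda$, so its Picard group is torsion. By Serre vanishing, some power of $\omega$ has a section $s_2$ which vanishes nowhere on this scheme. The affine opens $V_i=\{s_i\neq0\}$ cover $X$. In what follows, $V$ ranges over $V_1$, $V_2$ and $V_1\cap V_2$, and we write $\omega^*(V)=\bigoplus_{j\in\Z}\omega^j(V)$, with $\omega^j$ in degree $2j$.

\emph{Chromatic fracture.} Fix $\fp$, and let $E_s$ be the Morava E-theory at $s\in S$. By Cor.\,\ref{cor:K1}, the Frobenius structure on $U$ comes from an ordinary $\E_\infty$-ring $B$, and there are $\E_\infty$-maps $B\to L_{K(1)}E_s$ inducing the expansions at $s$. As $\omega^{p-1}$ is trivial on $U_k$, the open $V\cap U$ is the nonvanishing locus of some $r\in A$ which is nonzero modulo $p$. The element $r$ is a unit in each factor of $\cK$. So the maps above extend uniquely over $B[1/r]^\wedge_p$, and we define
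\[
B_\fp(V)=B[1/r]^\wedge_p\ \underset{\prod L_{K(1)}E_s}{\times}\ \prod_{s\in S\cap V}E_s.
\]
By the universal property of localisation, this is functorial in $V$. For each $j$, consider the sequence
\[
0\to\omega^j(V)^\wedge_\fp\to\omega^j(V\cap U)\oplus\prod_{s\in S\cap V}\omega^j\otimes R_s\to\prod_{s\in S\cap V}\omega^j\otimes\cK_s\to0,
\]
where $R_s$ and $\cK_s$ are the factors of $R$ and $\cK$. Its terms are $p$-complete and torsion-free. It is exact modulo $p$, because on an affine curve all polar parts occur. Hence it is exact, and $\pi_*B_\fp(V)=\omega^*(V)^\wedge_\fp$.

\emph{Arithmetic fracture.} Put $C(V)=\Q\otimes\prod_\fp B_\fp(V)$. Let $H(V)$ be the rational $\E_\infty$-ring given by $\Q\otimes\omega^*(V)$ with zero differential. This graded ring is smooth over a field of characteristic zero, so its cotangent complex over $\Q$ is a projective module. Thus, for an even rational $\E_\infty$-ring $C$, homotopy classes of $\E_\infty$-maps $H(V)\to C$ correspond bijectively to maps of homotopy rings: the higher Andr\'e--Quillen groups vanish, as do the derivations of odd degree. Compare \cite[\S9]{Beh14}.

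We obtain maps $H(V)\to C(V)$ which commute up to homotopy with restriction from $V_i$ to $V_1\cap V_2$. A choice of the two homotopies is all that a map of cospans requires. Define
\[
\Otop_X(V)=H(V)\underset{C(V)}{\times}\prod_\fp B_\fp(V).
\]
The arithmetic square for the torsion-free groups $\omega^j(V)$ shows that $\pi_*\Otop_X(V)=\omega^*(V)$.

\emph{The sheaf.} The restriction maps $\Otop_X(V_i)\to\Otop_X(V_1\cap V_2)$ are flat and induce open immersions on $\pi_0$. So the two affine spectral schemes glue to a nonconnective spectral scheme with underlying scheme $X$. By the invariance of the \'etale site \cite[Th.\,7.5.0.6]{HA}, its structure sheaf is an \'etale sheaf of even-periodic $\E_\infty$-rings with $\pi_2\cong\omega$.

The maps to $B[1/r]^\wedge_p$ and to $E_s$ show that $v_1$ is invertible on $U_k$ and that the height is two along $S$. So $p$, $v_1$ and $v_2$ satisfy Landweber's criterion, and the map $X\to\Mfg$ is flat. The claim about Frobenius structures follows from the naturality of $P$.
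\end{proof}

\section{Applications}\label{sec:applications}

It remains to find unobstructed sections. Over $\Fpbar$ this is a matter of cohomology. Over a finite field, the maps in Df.\,\ref{def:unobstructed} can have cokernels of Artin--Schreier type, which we avoid by a counting argument.

\subsection{Curves over the Witt vectors}

\begin{theorem}\label{thm:criterion}
Let $X$ be a curve over $W(\Fpbar)$, and let $\omega$ be a line bundle of positive degree with $\uH^1(\cE\otimes\omega^{p-1})=0$. Then a section of $\cE\otimes\omega^{p-1}$ is the Hasse section of an even-periodic refinement if and only if it is nondegenerate.
\end{theorem}

\begin{proof}
Necessity is Pr.\,\ref{prop:hasse}. By Th.\,\ref{thm:approx}, Pr.\,\ref{prop:glue} and Lm.\,\ref{lem:ordinary}, it suffices to show that a nondegenerate section $\fh$ is unobstructed. Use $v_1$ to identify $\cE\otimes\omega^{p-1}$ with $\cE(S)$.

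The bundle $\cE(S)$ surjects onto $\cO(S)$. Its quotient by the nowhere vanishing section $\fh$ is its determinant $\Omega^{-p}(2S)$. As $X_k$ is a curve, this gives (U1). Condition (U2) holds because $k$ is algebraically closed.

For the same reason $\ell$ is surjective, so (U3) is equivalent to $N_2+\kappa N_0=k_S$. By (U1), we have $k_S/N_2\cong\uH^1(\Omega^{-p}(S))$. Consider the connecting map
\[
\uH^0(\cO(S))\to\uH^1(\Omega^{-p}(S))
\]
of the extension $\cE(S)$, which is surjective by hypothesis. A function $r=r_{-1}x^{-1}+\cdots$ lifts to $r(1,\theta)$ away from $S$ and to $r(1,0)$ near $S$. The difference $r\theta$ has leading term $\kappa r_{-1}x^{-2}$. So the image of the connecting map is the image of $\kappa N_0$ in $k_S/N_2$, which proves (U3).
\end{proof}

\begin{theorem}\label{thm:threshold}
Let $X$ be a curve of genus $g\geq1$ over $W(\Fpbar)$, and let $\omega$ have degree $d$. If $\omega$ is realisable, then $d\geq g-1$, and equality implies that $\omega^{2(p-1)}\cong\Omega^{p-1}$ on $X_k$. If $(p-1)(d-g+1)\geq4g-1$, then $\omega$ is realisable. For $p>4g$, all line bundles of degree $d$ are realisable if and only if $d\geq g$.
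\end{theorem}

\begin{proof}
If $\omega$ is realisable, then Pr.\,\ref{prop:hasse} and Lm.\,\ref{lem:wronskian} give a nonzero section of $\Omega^{1-p}\otimes\omega^{2(p-1)}$. This line bundle has degree $2(p-1)(d-g+1)$, and the first claim follows.

The second hypothesis says that $(p-1)d-2>(p+3)(g-1)$. By Cor.\,\ref{cor:vanishing}, the bundles $\cE\otimes\omega^{p-1}$ and $\cE\otimes\omega^{p-1}(-2s)$ have vanishing $\uH^1$ for every point $s$. So the sections of $\cE\otimes\omega^{p-1}$ surject onto its first-order jets at $s$. The conditions that $\fh$ vanish at $s$, or that $v_1$ have a multiple zero at $s$, therefore each have codimension two. As $s$ varies in a curve, a general section is nondegenerate, and Th.\,\ref{thm:criterion} applies.

If $p>4g$, the second hypothesis holds for all $d\geq g$. In degree $g-1$, only finitely many of the infinitely many line bundles on $X_k$ satisfy $\omega^{2(p-1)}\cong\Omega^{p-1}$, and every line bundle on $X_k$ lifts to $X$.
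\end{proof}

\subsection{Curves over number rings}

We first recall a standard consequence of the Riemann hypothesis for curves; see \cite[Ch.\,9]{Ros02} for the estimates used.

\begin{lemma}\label{lem:prime}
Let $C$ be a curve of genus $g$ over $\F_q$. Every divisor class of degree $n>14g$ contains a closed point.
\end{lemma}

\begin{proof}
For $g=0$, this holds because there are irreducible polynomials of every degree. Let $g\geq1$, and put $H=\#\Pic^0(C)$, so that $H\leq(1+\sqrt q)^{2g}\leq q^{3g}$. Choose a class of degree one, and extend the characters $\chi$ of $\Pic^0(C)$ to be trivial on it. By Weil's theorem, the sum
\[
\sum_{\deg s\,\mid\,n}\deg(s)\,\chi(s)^{n/\deg s}
\]
has absolute value at most $2gq^{n/2}$ for $\chi\neq1$, and it is at least $q^n-2gq^{n/2}$ for $\chi=1$. By orthogonality, the closed points $s$ for which $(n/\deg s)\,s$ lies in the given class have total degree at least $q^n/H-2gq^{n/2}$. Those of degree less than $n$ contribute at most
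\[
\sum_{m\leq n/2}\#C(\F_{q^m})\leq(4g+4)q^{n/2}.
\]
It now suffices to note that $q^{n/2}/H\geq q^{4g}>6g+4$.
\end{proof}

\begin{prop}\label{prop:finite}
Let $k=\F_q$, let $X$ be a curve of genus $g$ over $W(k)$, and let $\deg\omega>14g$. Then $\cE\otimes\omega^{p-1}$ has an unobstructed nondegenerate section.
\end{prop}

\begin{proof}
Put $n=(p-1)\deg\omega$. By Lm.\,\ref{lem:prime}, we can choose $v_1\in\uH^0(\omega^{p-1})$ whose divisor $S$ is a single closed point. Thus $k_S$ is a field with $q^n$ elements. We have $n>(p+1)(2g-2)$ and $n>2g-2$, so
\[
\uH^1(\Omega^{-p}(S))=\uH^1(\cO(S))=0.
\]
This gives (U1) and $N_2=k_S$. It also shows that $v_1$ lifts to a section $\fh$ of $\cE\otimes\omega^{p-1}$. As the lift varies, its residue $\kappa$ runs through a coset of $N_1$.

Let $M\subseteq k_S$ be the set of values at $S$ of the sections of $\Omega^{p+1}$, written in the basis $dx^{p+1}$. Write $\Tr$ for the trace from $k_S$ to $\F_p$. By Serre duality, $M$ is the annihilator of $N_1$ under the trace form. Likewise, the annihilator of $N_0$ is the set of values of the sections of $\Omega$.

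We claim that $\fh$ can be chosen so that
\begin{equation}\label{eq:generic}
\kappa\neq0,\qquad\text{and}\qquad\zeta\kappa^{-1}\notin M\ \text{ for all }\zeta\in k_S\text{ with }\zeta^{p^2-1}=1.
\end{equation}
Let $r=\dim_kM$. There are $q^{n-r}$ available values of $\kappa$, and at most $1+(p^2-1)(q^r-1)$ of them violate \eqref{eq:generic}. If $g=0$, then $r=0$ and the claim is clear. If $g\geq1$, then $r\leq(2p+1)g\leq5(p-1)g$, so $n-r\geq r+2$. Fewer than $q^{r+2}$ values are excluded, which proves the claim. Such a section $\fh$ is nondegenerate.

To check (U2), consider an $\F_p$-linear functional on the target which kills the image. It is given by a pair $(\xi,\eta)$ with $\xi\kappa^{-1}\in M$ and
\[
\Tr\bigl(\xi(f+f^p)+\eta(f-h+h^p)\bigr)=0\qquad\text{for all }f,h\in k_S.
\]
Varying $h$ gives $\eta^p=\eta$. Varying $f$ then gives $\xi^p+\xi+\eta=0$, and hence $\xi^{p^2}=\xi$. By \eqref{eq:generic} we have $\xi=0$, and so $\eta=0$.

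Since $N_2=k_S$, condition (U3) says that $\ell(k_S)+N_0=k_S$. Suppose that $\xi\neq0$ annihilates both summands. The equation $\Tr(\xi\ell(t))=0$ for all $t$ gives $\xi^{p^2}=\kappa^{1-p}\xi$, so $\zeta=\kappa\xi^{p+1}$ lies in $\F_p^\times$. Moreover, $\xi$ is the value of a section $\alpha$ of $\Omega$. Then $\zeta\kappa^{-1}$ is the value of $\alpha^{p+1}$, which contradicts \eqref{eq:generic}.
\end{proof}

\begin{theorem}\label{thm:integral}
Let $\Lambda$ be as in Th.\,\ref{thmA}, and let $X$ be a curve of genus $g$ over $\Lambda$. Every line bundle $\omega$ of degree greater than $14g$ is realisable, by a refinement of height two at every maximal ideal of $\Lambda$.
\end{theorem}

\begin{proof}
Each completion $\Lambda^\wedge_\fp$ is the ring of Witt vectors of a finite field. So Pr.\,\ref{prop:finite} and Th.\,\ref{thm:approx} provide a gluing datum at each $\fp$, and we apply Pr.\,\ref{prop:glue}.
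\end{proof}

\begin{remark}
The ramified primes must be inverted. Suppose that $X$ has a refinement and that $\fp$ has ramification index at least two, with uniformiser $\varpi$. The $K(1)$-localisation provides a Frobenius lift $\psi$ near the generic point of the fibre over $\fp$. As $\psi(p)=p$, the element $\psi(\varpi)$ has valuation one there. But it is congruent to $\varpi^p$ modulo $p$, so it has valuation at least two.
\end{remark}

\subsection{Global sections and their spectral sequences}

Let $(X,\Otop_X)$ be a refinement as in Th.\,\ref{thm:integral}. As $X$ is covered by two affines, its descent spectral sequence lies on the lines $0$ and $1$ and collapses. Thus
\[
\pi_{2j}\Otop_X(X)=\uH^0(X,\omega^j)\qquad\text{and}\qquad\pi_{2j-1}\Otop_X(X)=\uH^1(X,\omega^j).
\]

\begin{cor}\label{cor:rings}
For $X$ and $\omega$ as in Th.\,\ref{thm:integral}, there is a connective even $\E_\infty$-ring with homotopy ring $\bigoplus_{j\geq0}\uH^0(X,\omega^j)$. It has height two at every prime not invertible in $\Lambda$, and it determines the scheme $X$.
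\end{cor}

\begin{proof}
Take the connective cover of $\Otop_X(X)$. The groups $\uH^1(X,\omega^j)$ vanish for $j\geq1$, since $\deg\omega>2g-2$. The scheme $X$ is $\operatorname{Proj}$ of the homotopy ring. The statement about heights follows from Th.\,\ref{thm:integral}.
\end{proof}

\begin{example}
Take $X=\mathbf{P}^1_\Z$ and $\omega=\cO(1)$. We obtain a complex orientable $\E_\infty$-ring with homotopy ring $\Z[x,y]$, where $|x|=|y|=2$. For every prime $p$, the binary forms $v_1$ and $v_2$ have no common zero over $\Fpbar$, so $(p,v_1,v_2)$ is a regular sequence with finite quotient. This is an analogue of $\mathrm{tmf}_1(5)$ in which no prime is inverted.
\end{example}

Finally, we place these examples in the framework of \cite{CDvN}. That paper constructs an $\MU$-synthetic $\E_\infty$-ring $\Osyn_X(X)$ which implements the descent spectral sequence and has connective cover $\nu(\Otop_X(X))$. Put $Y=X\times_{\Mfg}\Spec L$, where $L$ is now the Lazard ring. For tame refinements, and so for schemes, it is shown in \cite[\S3.3]{CDvN} that $\Osyn_X(X)$ is $(-n)$-connective if and only if $\uH^s(Y,\omega^t)=0$ for all $s>n$ and all $t$.

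\begin{cor}
For every refinement as in Th.\,\ref{thm:integral}, the synthetic spectrum $\Osyn_X(X)$ is $(-1)$-connective but not connective. In particular, it is not the synthetic analogue of $\Otop_X(X)$.
\end{cor}

\begin{proof}
The map $Y\to X$ is affine, so $\uH^s(Y,\omega^t)=0$ for $s>1$. The group $\uH^1(Y,\omega^t)$ is $\uH^1$ of the sheaf $\pi_{2t}(\MU\otimes\Otop_X)$ on $X$. The unit of $\MU$ splits rationally, so this group rationally contains $\uH^1(X_\Q,\omega^t)$, which is nonzero for $t\ll0$.
\end{proof}

So the discrepancy between the descent and Adams--Novikov spectral sequences found for $\mathrm{Tmf}$ in \cite{CDvN} occurs on every curve over $\Lambda$.

\end{document}
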